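\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{The fixed point problem}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Corollary \ref{reductive}}
\newtheorem*{introC}{Corollary \ref{fields}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\KK{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\OO{\mathcal{O}}
\def\YY{\mathcal{Y}}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\Aut{\mathrm{Aut}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\Sz{\mathrm{Sz}}
\def\Pic{\mathrm{Pic}}
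\def\Cl{\mathrm{Cl}}
\def\Res{\mathrm{Res}}
\def\dv{\mathrm{div}}
\def\kbar{\overline{\kappa}}
\def\wt{\widetilde}

\begin{document}

\title[The fixed point problem for affine $3$-space]{Acyclic $2$-complexes and the fixed point problem for affine $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite group of polynomial automorphisms of $\C^3$ has a fixed point.
This completes the solution of the fixed point problem for reductive groups in dimension $3$.
It follows that, over any field $k$ of characteristic $0$, the groups $\Aut(\A^3_k)$ and $\GL_3(k)$ have the same finite subgroups up to isomorphism.
The proof attaches an acyclic $2$-complex to the action and uses the work of Oliver--Segev to reduce to the icosahedral group, which is then treated with the equivariant minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

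The study of reductive group actions on the complex affine space $\A^n$ has been guided by T. Kambayashi's conjecture that every such action becomes linear after a polynomial change of coordinates \cite{Kam}.
This is true for $n\leq 2$.
Ten years later G. Schwarz found counterexamples in higher dimensions \cite{Sch}, and counterexamples for finite groups soon followed \cite{MMP}.
Those actions live on equivariant vector bundles over representations, so they do have fixed points.
The following weaker question is one of the problems in H. Kraft's list \cite{Kra}.

\begin{problem}
Does every algebraic action of a reductive group on $\A^n$ have a fixed point?
\end{problem}

Smith theory gives a positive answer for groups of prime power order.
T. Petrie and J. Randall extended this to the finite groups $G$ having a series $P\triangleleft H\triangleleft G$ with $H/P$ cyclic and with $P$ and $G/H$ of prime power order \cite{PR}.
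By a theorem of R. Oliver, these are exactly the groups which have a fixed point on every finite acyclic complex \cite{Oli}.
For $n=3$, Kraft and P. Russell proved that faithful actions of non-finite reductive groups are linearizable \cite{KR}, building on the case of $\C^*$ \cite{KKMR}.
S. Lamy and P. Przytycki linearized the finite groups of tame automorphisms of $\A^3$ \cite{LP}, but not every automorphism is tame \cite{SU}.
To our knowledge, the problem has remained open for finite groups acting on $\A^3$.
Topology alone cannot decide it: removing the fixed point from M. Morimoto's one fixed point action on $S^6$ \cite{Mor} gives a smooth action of $A_5$ on $\mathbb{R}^6$ without fixed points.

We settle this case.

\begin{introA}
Every algebraic action of a finite group on $\A^3$ has a fixed point.
\end{introA}

Together with \cite{KR}, this answers the problem in dimension $3$.

\begin{introB}
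Every algebraic action of a reductive group on $\A^3$ has a fixed point.
\end{introB}

We also obtain the list of finite subgroups of the affine Cremona group in three variables.

\begin{introC}
Let $k$ be a field of characteristic $0$.
Every finite subgroup $G$ of $\Aut(\A^3_k)$ is isomorphic to a subgroup of $\GL_3(k)$.
If $G$ is not cyclic, it fixes a $k$-rational point.
\end{introC}

The first half of the proof uses the idea by which K.I. Piterman, I. Sadofschi Costa and A. Viruel proved Quillen's conjecture in $p$-rank $3$ \cite{PSV}.
Once a group acts on an acyclic complex of dimension $2$, the results of Oliver and Y. Segev \cite{OS} describe the action in terms of a normal subgroup which fixes a point.
In \cite{PSV} the complex is made of $p$-subgroups.
Here no such complex is given.
However, a finite group with Jacobian $1$ acts freely on $\A^3$ outside finitely many lines and points, and in Section \ref{reduction} we build the complex from these, by attaching free cells as in \cite{Oli}.
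This proves the theorem for every group except $A_5$.
Through \cite{OS}, this step depends on the classification of the finite simple groups.

In Section \ref{icosahedral} we treat $A_5$ by running an equivariant minimal model program on a compactification of $\A^3$.
The use of this program for affine varieties goes back to Miyanishi and Tsunoda \cite{MT}; see \cite{Kis} for threefolds.
We find an invariant polynomial whose general fibers are affine quadrics, and its restrictions to two fixed lines locate the fixed point.

A related question, due to J.-P. Serre, asks for rational fixed points of groups of prime power order over arbitrary fields \cite{Ser}; see \cite{EN,Hau}.
We do not answer it for cyclic groups, and we do not prove that the actions in Theorem \ref{main} are linearizable.

\section{Finite groups acting on acyclic complexes}

This section collects the topological results we need.
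A \textit{$G$-complex} is a $G$-CW complex, and \textit{acyclic} refers to integral homology.
The following statement combines the two main theorems of \cite{OS}; compare \cite[Sections 2 and 3]{PSV}.

\begin{theorem}[{\cite[Theorems A and B]{OS}}]\label{OSthm}
Let $G\neq 1$ be a finite group and $\K$ a finite acyclic $G$-complex of dimension at most $2$.
Let $N$ be generated by the normal subgroups of $G$ which fix a point of $\K$.
Then $\K^N$ is acyclic.
If $N=1$, then $G$ is one of the groups
\begin{itemize}
\item $\PSL_2(2^k)$ with $k\geq 2$,
\item $\PSL_2(q)$ with $q\geq 5$ and $q\equiv\pm3 \pmod 8$,
\item $\Sz(2^k)$ with $k\geq 3$ odd.
\end{itemize}
\end{theorem}

\begin{theorem}[Smith, {\cite[Chapter III]{Bre}}]\label{smith}
If a finite $p$-group acts smoothly on an $\F_p$-acyclic manifold, the fixed point set is $\F_p$-acyclic.
In particular it is nonempty and connected.
\end{theorem}

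\begin{theorem}[Rim, {\cite[Section VI.8]{Bro}}]\label{rim}
Let $G$ be finite.
A $\Z G$-module which is free over $\Z$ and has finite projective dimension is projective.
\end{theorem}

\section{Reduction to the icosahedral group}\label{reduction}

From now on $X=\A^3$, and $G$ is a finite group acting faithfully and algebraically on $X$.
A \textit{line} is a closed curve in $X$ isomorphic to $\A^1$.
A finite group acting on a line fixes the barycenter of an orbit, and this is its only fixed point unless the action is trivial.
The Jacobian determinant of an automorphism of $X$ is constant, so it defines a character $G\to\C^*$.
We write $G_0$ for its kernel.

The real polynomial $\sum_{g\in G}\|gx\|^2$ is invariant and proper, and it has finitely many critical values.
Hence $X$ retracts equivariantly onto a compact $G$-manifold with boundary, and it has the $G$-homotopy type of a finite $G$-complex (cf. \cite{PR}).

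Recall that a finite group of automorphisms of an irreducible complex variety can be linearized analytically near a smooth fixed point.
In particular it acts faithfully on the tangent space at that point.

\begin{lemma}\label{lines}
Let $1\neq H\leq G_0$.
If $H$ is a $p$-group, then $X^H$ is a point or a line.
In general, $X^H$ is a finite set or a line.

\begin{proof}
The set $X^H$ is a smooth closed subvariety, and $H$ embeds in $\SL(T_xX)$ for each $x\in X^H$.
A nontrivial subgroup of $\SL_3(\C)$ fixes no plane pointwise, so $\dim X^H\leq 1$.
If $H$ is a $p$-group, then $X^H$ is $\F_p$-acyclic by Theorem \ref{smith}, and the only $\F_p$-acyclic smooth affine curve is $\A^1$.
In general, $X^H$ is closed in $X^P$ for a subgroup $P\leq H$ of prime order.
\end{proof}
\end{lemma}

\begin{proposition}\label{complex}
Suppose that $G=G_0\neq 1$.
There is a finite acyclic $G$-complex $\K$ of dimension at most $2$ such that $\K^H\simeq X^H$ for every $1\neq H\leq G$.

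\begin{proof}
Call a point \textit{special} if it belongs to a finite set of the form $X^H$ with $H\neq 1$.
Two distinct lines $X^H$ and $X^{H'}$ meet in $X^{\langle H,H'\rangle}$, which consists of special points.
On each line $L=X^H$ choose a point fixed by the stabilizer of $L$, and make these choices equivariantly.
Let $\Gamma_L\subset L$ be the tree formed by this point and the real segments joining it to the special points of $L$.
Let $\Gamma_0$ be the union of the special points and the trees $\Gamma_L$.
After subdivision, $\Gamma_0$ is a finite nonempty $G$-graph.
By Lemma \ref{lines}, for $H\neq 1$ either $\Gamma_0^H=X^H$, or $X^H$ is a line $L$ and $\Gamma_0^H=\Gamma_L$.

Attach finitely many free orbits of edges to $\Gamma_0$ to get a connected graph $\Gamma$, and extend the inclusion to a $G$-map $\Gamma\to X$.
This map is a homotopy equivalence on the fixed sets of all $H\neq 1$.
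Replace $X$ by a finite $G$-complex and let $M$ be the mapping cone.
Then $M^H$ is acyclic for all $H\neq 1$.
The family of these subcomplexes is closed under intersection, so their union $M^s$ is acyclic by Mayer--Vietoris.
Therefore $C_*(M,M^s)$ is a bounded complex of finitely generated free $\Z G$-modules whose only nonzero homology group is $H_2(M)\cong H_1(\Gamma)$.
The module of $2$-cycles is stably free, so $H_1(\Gamma)$ has a finite resolution by finitely generated stably free modules.
By Theorem \ref{rim} it is projective, and hence it is stably free.

After attaching finitely many free orbits of loops to $\Gamma$, we may assume that $H_1(\Gamma)$ is a free $\Z G$-module.
Let $\K$ be obtained by attaching a free orbit of $2$-cells for each element of a basis.
Then $\K$ is acyclic and $\K^H=\Gamma_0^H$ for $H\neq 1$.
\end{proof}
\end{proposition}

\begin{theorem}\label{reductionthm}
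Suppose that $G=G_0\neq 1$.
Then either $X^G$ is a point or a line, or else $X^G=\emptyset$ and $G\cong A_5$.

\begin{proof}
Apply Theorem \ref{OSthm} to the complex $\K$ of Proposition \ref{complex}.
If $N\neq 1$, then $X^N\simeq \K^N$ is acyclic, so it is a point or a line by Lemma \ref{lines}.
Since $N\triangleleft G$, the group $G$ acts on $X^N$ and fixes a point there.
Thus $N=G$ by the definition of $N$, and we are in the first case.

If $N=1$, then $X^G=\emptyset$ and $G$ is one of the groups in Theorem \ref{OSthm}.
By Lemma \ref{lines}, the normalizer of any nontrivial $p$-subgroup of $G$ has a fixed point, so it embeds in $\SL_3(\C)$.
The groups $\PSL_2(2^k)$ and $\Sz(2^k)$ contain $(\Z/2)^k$, which embeds in $\SL_3(\C)$ only for $k\leq 2$.
This leaves $\PSL_2(4)\cong A_5$.
For odd $q$, a Borel subgroup of $\PSL_2(q)$ is $\F_q\rtimes C_{(q-1)/2}$, and the cyclic factor permutes freely the nontrivial characters of $\F_q$.
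Hence $(q-1)/2\leq 3$.
As $q\geq 5$ and $q\equiv\pm 3\pmod 8$, we get $q=5$ and again $G\cong A_5$.
\end{proof}
\end{theorem}

\section{The icosahedral case}\label{icosahedral}

In this section $G=A_5$.
Since $G$ is perfect, $G=G_0$ and every semi-invariant of $G$ is invariant.
We use the following properties of $G$.
\begin{enumerate}
\item[(A1)] $G$ acts trivially on every set with at most four elements, and on every complex representation of dimension at most $2$.
So if $G$ acts faithfully on an irreducible surface, it fixes no smooth point.
\item[(A2)] If $G$ acts faithfully on $\PP^1$, every orbit has at least $12$ points.
So a nonzero invariant $\Q$-divisor on $\PP^1$ whose nonzero coefficients are all at least $1/2$ has degree at least $6$.
\end{enumerate}

For singularities of pairs, adjunction and Kawamata--Viehweg vanishing we refer to \cite{KM,Kol}, and for the equivariant minimal model program to \cite[Example 2.21]{KM} and \cite{Pro}.
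We write $\kbar$ for the logarithmic Kodaira dimension.
Thus $\kbar(S)=-\infty$ means that the smooth variety $S$ has no nonzero logarithmic pluricanonical form.
A logarithmic $m$-canonical form has poles of order at most $m$ along the boundary divisors of any normal compactification, and this remains true after pulling back by a finite cover.
We also need two theorems.

\begin{theorem}[Miyanishi \cite{Miy}]\label{miyanishi}
The kernel of a nonzero locally nilpotent derivation of $\C[x,y,z]$ is a polynomial ring in two variables.
\end{theorem}

\begin{theorem}[Belousov \cite{Bel}]\label{belousov}
A projective surface with klt singularities, Picard number $1$ and ample anticanonical class has at most four singular points.
\end{theorem}

The next lemma is well known.

\begin{lemma}\label{simplex}
Let $(Y,\Theta)$ be a projective dlt pair with $-(K_Y+\Theta)$ ample.
Then the components of $\lfloor\Theta\rfloor$ have a common point, and there are at most $\dim Y$ of them.

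\begin{proof}
For a curve we have $\deg\Theta<2$ and the claim is clear.
In general, let $D_1$ be a component of $\lfloor\Theta\rfloor$.
By \cite[Theorems 4.16 and 4.19]{Kol}, adjunction gives a pair on $D_1$ satisfying the same hypotheses, whose reduced boundary consists of the intersections of $D_1$ with the other components.
By induction, $D_1$ and all the components meeting it have a common point.
This holds for every component, and $\lfloor\Theta\rfloor$ is connected by the Koll\'ar--Shokurov theorem \cite[Theorem 5.48]{KM}.
Hence all the components have a common point.
In a dlt pair, a nonempty intersection of $r$ components has codimension $r$.
\end{proof}
\end{lemma}

\begin{definition}
A \textit{Mori model} is a projective dlt $G$-pair $(Y,D)$ with $D$ reduced, together with a $G$-morphism $\pi\colon Y\to Z$ with connected fibers onto a normal variety of dimension at most $2$, such that:
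\begin{enumerate}
\item[(M1)] $U=Y\setminus D$ is $G$-isomorphic to a dense open subset of $X$;
\item[(M2)] the $G$-invariant divisors on $Y$ are $\Q$-Cartier and span a one-dimensional subspace of $N^1(Y/Z)$;
\item[(M3)] $D$ and $-(K_Y+D)$ are $\pi$-ample.
\end{enumerate}
\end{definition}

We say that $f\in\C[X]^G$ is \textit{negative} if it is nonconstant and every component $S$ of a general fiber of $f$ has $\kbar(S)=-\infty$.

\begin{lemma}\label{mmp}
A Mori model exists.
If there is a negative invariant polynomial $f$, there is a Mori model with $\dim Z\geq 1$.

\begin{proof}
Let $T$ be a point for the first claim, and $T=\PP^1$ with the trivial action for the second.
Embed $X$ in a representation, take its projective closure, and resolve equivariantly by blowing up at infinity.
This gives a smooth projective $G$-variety $Y_0\supset X$ with a $G$-morphism to $T$, which extends $f$ in the second case.
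The boundary $D_0$ has simple normal crossings and is the support of an effective ample invariant divisor $H_0$.

Run the $G$-equivariant $(K_{Y_0}+D_0)$-minimal model program over $T$ with scaling of $H_0$.
It produces dlt pairs $(Y_i,D_i)$ on which invariant divisors are $\Q$-Cartier.
The transform $H_i$ of $H_0$ is effective with support $D_i$.
The general fiber of $X\to T$ has $\kbar=-\infty$, so by log abundance \cite{KMM} the program ends with a $G$-Mori fiber space $\pi\colon Y\to Z$ over $T$.
This gives (M2), and $\dim Z\geq\dim T$.

Each extremal ray $R$ in the program satisfies
$$(K_{Y_i}+D_i)\cdot R<0,\qquad (K_{Y_i}+D_i+\lambda H_i)\cdot R=0$$
for some $\lambda>0$.
Hence $H_i\cdot R>0$.
For the last ray this shows that $D$ dominates $Z$, and (M3) follows from (M2).

For (M1) we check that $Y_{i+1}\setminus D_{i+1}$ is an open subset of $Y_i\setminus D_i$.
If the step is a contraction $c$ with exceptional divisor $E$, then $c^*H_{i+1}=H_i+\alpha E$.
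Here $\alpha>0$ because $E\cdot R<0$, and therefore $c(E)\subseteq D_{i+1}$.
If the step is a flip, then $H_{i+1}$ is negative on the flipped curves, so they lie in $D_{i+1}$.
In both cases the inverse map is an open embedding outside $D_{i+1}$.
\end{proof}
\end{lemma}

We now consider the possible dimensions of $Z$.

\begin{proposition}\label{dim2}
There is no Mori model with $\dim Z=2$.

\begin{proof}
By (M3), a general fiber of $\pi$ is a rational curve on which $D$ has degree $1$.
So the generic fiber of $U\to Z$ is an affine line over $\C(Z)$, and $X$ contains an open set $Z_0\times\A^1$, with $Z_0\subseteq Z$ affine and open.
Its complement is the zero set of a polynomial $h$, so $\C[X]_h=\OO(Z_0)[s]$.
Being a unit of this ring, $h$ lies in $\OO(Z_0)$.
For large $m$, the derivation $h^m\partial_s$ preserves $\C[X]$ and is locally nilpotent.
Its kernel $A=\C[X]\cap\C(Z)$ is $G$-stable and has fraction field $\C(Z)$.
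By Theorem \ref{miyanishi}, $\operatorname{Spec}A\cong\A^2$.
The action of $G$ on this plane is linearizable \cite{Kam}, so it is trivial by (A1).
Then $G$ acts faithfully on the affine line over $\C(Z)$.
This is impossible, because the automorphism group of that line is solvable.
\end{proof}
\end{proposition}

\begin{proposition}\label{dim1}
If there is a Mori model with $\dim Z=1$, then $X^G\neq\emptyset$.

\begin{proof}
The curve $Z$ is rational.
Write $\KK=\C(Z)=\C(t)$ and $t=f_1/f_2$, with $f_1,f_2\in\C[X]$ coprime.
Since $G$ acts on $t$ by M\"obius transformations and the units of $\C[X]$ are constant, the span of $f_1$ and $f_2$ is $G$-stable.
By (A1), $G$ acts trivially on it, and hence on $Z$.

\smallskip
\textit{Step 1: the generic fiber.}
Let $F$ be the geometric generic fiber of $\pi$ and let $C=D|_F$.
Then $G$ acts faithfully on $F$, the pair $(F,C)$ is dlt, $F\setminus C$ is smooth, and $C$ and $-(K_F+C)$ are ample.
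By Lemma \ref{simplex}, $C$ has at most two components.
If it had two, then by adjunction they would meet in a single point, which would be a smooth point of $F$ fixed by $G$.
So $C$ is irreducible by (A1).
By adjunction, $C\cong\PP^1$ and its different has degree less than $2$.
The action on $C$ is faithful by (A1).
Each singular point of $F$ on $C$ contributes at least $1/2$ to the different, so $F$ is smooth by (A2).

By (M2), $C\equiv-\lambda K_F$ with $0<\lambda<1$.
Thus $F$ is a del Pezzo surface.
It has no $(-1)$-curve $E$, since $C\cdot E=\lambda$ is not an integer.
If $F=\PP^2$, an involution of $G$ fixes pointwise a line different from $C$.
Then it fixes a surface in $X$, contradicting Lemma \ref{lines}.
Therefore $F=\PP^1\times\PP^1$ and $C$ has bidegree $(1,1)$.
As $G$ preserves both rulings, we may write $F=C\times C$, with the diagonal action and with $C$ as the diagonal.

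\smallskip
\textit{Step 2: we may take $t$ to be a polynomial.}
We first find a nonconstant $h\in\C[X]\cap\KK$.
If $X\setminus U$ contains a surface, let $h$ be its equation.
Then $h$ is a unit on $F\setminus C$, so it is constant on $F$ and $h\in\KK$.
Otherwise $\OO(U)=\C[X]$.
Let $\Phi$ be a general closed fiber of $\pi$.
Since $\Cl(U)=0$, there is a polynomial $h$ whose divisor on $U$ is $\Phi\cap U$.
Again $h$ is a unit on $F\setminus C$, and $h\in\KK$.

After a M\"obius transformation we may assume that $h$, as a function of $t$, has a pole at $t=\infty$.
Since $h$ is a polynomial and $f_1,f_2$ are coprime, $f_2$ is then constant.
So $t\in\C[X]^G$.

\smallskip
\textit{Step 3: the fixed lines.}
Every subgroup of $\PGL_2(\overline{\KK})$ isomorphic to $A_5$ is conjugate to one defined over $\C$ and has trivial centralizer.
Thus we may identify $C$ equivariantly with the base change of an icosahedral $\PP^1_\C$.
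The Galois action on $C$ commutes with $G$, so it is the standard one.
In particular, the two fixed points $x_g,y_g\in C$ of each element $g\neq 1$ are $\KK$-rational.

The fixed points of $g$ in $F\setminus C$ are $(x_g,y_g)$ and $(y_g,x_g)$.
An element of the Galois group exchanges them if and only if it exchanges the two rulings.
So the fixed scheme of $g$ on the generic fiber of $U\to Z$ is $\operatorname{Spec}\KK'$, for a quadratic \'etale $\KK$-algebra $\KK'$ which does not depend on $g$.
If $g$ has prime order, Lemma \ref{lines} now shows that $X^g$ is a line $L_g$, that $t|_{L_g}$ has degree $2$, and that $\C(L_g)\cong\KK'$ over $\KK$.

\smallskip
\textit{Step 4: the fixed point.}
Choose $\rho,\tau\in G$, of orders $3$ and $2$, generating a copy of $S_3$.
Let $V$ be the four-group containing $\tau$.
Neither $V$ nor $S_3$ fixes a line pointwise, since neither embeds in $\SL_2(\C)$.
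So $V$ acts on $L_\tau$ as the reflection in a point $p$, and $\tau$ acts on $L_\rho$ as the reflection in a point $p'$.
Let $s$ and $s'$ be coordinates on these lines, centered at $p$ and $p'$.
Since $t$ is invariant and has degree $2$ on each line, we can scale them so that
$$t|_{L_\tau}=t(p)+s^2,\qquad t|_{L_\rho}=t(p')+s'^2 .$$
By Step 3, $\KK(\sqrt{t-t(p)})\cong\KK(\sqrt{t-t(p')})$ over $\KK=\C(t)$.
Hence $t(p)=t(p')$.
But $p'$ is fixed by $\tau$, so it lies on $L_\tau$, and the first formula gives $p'=p$.
This point is fixed by $V$ and by $S_3$, which generate $G$.
\end{proof}
\end{proposition}

It remains to study the Mori models in which $Z$ is a point.
Then $D$ is ample and $U$ is affine.
We show that each of them gives a negative polynomial.

\begin{proposition}\label{dim0open}
If $Z$ is a point and $U\neq X$, there is a negative invariant polynomial.

\begin{proof}
Since $U$ is affine, $X\setminus U$ is a surface, and its reduced equation $h$ is invariant.
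Let $S\subset U$ be a component of a general fiber $h=c$.
Let $S^\nu$ be the normalization of its closure in $Y$, and let $B$ be the reduced curve $S^\nu\setminus S$.
Fix $m>0$ such that $m(K_Y+D)$ is Cartier.
Division by $(dh/h)^m$ identifies $\OO(m(K_Y+D))|_S$ with $\OO(mK_S)$.
We claim that this extends to an isomorphism with $\OO(m(K_{S^\nu}+B))$ at the generic point of each component of $B$.

Let $\Lambda\subset D$ be the image of such a component.
The divisor of $h$ on $Y$ is supported on $D$.
If $h$ is indeterminate along $\Lambda$, then $\Lambda$ lies on two components of $D$.
As $(Y,D)$ is dlt, near a general point of $\Lambda$ there are analytic coordinates with $D=\{xy=0\}$ and $h=x^\alpha y^{-\beta}$, where $\alpha,\beta>0$.
Each branch of the fiber is parametrized by $(s,z)$, with $x$ and $y$ monomials in $s$.
The quotient of $\frac{dx}{x}\wedge\frac{dy}{y}\wedge dz$ by $dh/h$ restricts to a nonzero constant multiple of $\frac{ds}{s}\wedge dz$, as required.
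If $h$ is defined at a general point of $\Lambda$ then, because $c$ is general, $Y$ and $D$ are smooth there and the fiber is transversal to $D$.
The claim is clear in this case.

It follows that a logarithmic $m$-canonical form on $S$ is a section of the pull-back of $\OO(m(K_Y+D))$ to $S^\nu$.
This line bundle has ample inverse, so the form vanishes.
Thus $\kbar(S)=-\infty$.
\end{proof}
\end{proposition}

Suppose now that $Z$ is a point and $U=X$.
By Lemma \ref{simplex} and (A1), every component of $D$ is invariant.
We have $H^1(Y,\OO_Y)=0$ by Kawamata--Viehweg vanishing.
So by (M2), two components would have linearly equivalent positive multiples, and this would give a nonconstant unit on $X$.
Hence $D$ is irreducible, $(Y,D)$ is plt and $\Cl(Y)=\Z D$.
The form $\omega=dx\wedge dy\wedge dz$ has divisor $-(a+1)D$, where $a\geq 1$ by (M3).
Kawamata--Viehweg vanishing also gives
\begin{equation}\label{vanishing}
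H^i(Y,\OO_Y(mD))=0\qquad (i>0,\ m\geq 0).
\end{equation}

To make $D$ Cartier we pass to the Deligne--Mumford stack
$$\YY=\Big[\operatorname{Spec}_Y\bigoplus_{m\in\Z}\OO_Y(mD)\Big/\mathbb{G}_m\Big],$$
as in \cite{AH}.
Its charts are the local index one covers of $D$, which are \'etale in codimension $1$.
Its coarse space is $Y$, and $\YY\to Y$ is an isomorphism over $X$ and over the generic point of $D$.
The preimage $\DD$ of $D$ is a Cartier divisor.
Since $(\YY,\DD)$ is plt, $\DD$ is normal and klt.
Let $\NN=\OO_\YY(\DD)|_\DD$, and let $p\colon\DD\to D$ be the map to the coarse space.
By adjunction and the Hurwitz formula,
\begin{equation}\label{adjunction}
-a\NN\sim K_\DD=p^*(K_D+\Delta),\qquad \Delta=\sum_j\Big(1-\frac1{e_j}\Big)C_j ,
\end{equation}
where $C_j\subset D$ are the curves over which $p$ is ramified and $e_j\geq2$ are the ramification indices.
The pair $(D,\Delta)$ is klt and $-(K_D+\Delta)$ is ample.
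The group $G$ acts faithfully on $D$, since otherwise it would embed in the automorphism group of the normal line at a general point of $D$.

\begin{lemma}\label{boundary}
We have $\Pic(\DD)=\Z\NN$.
The surface $D$ is either $\PP^2$ or a cone $\PP(1,1,n)$ with $n\geq 2$.

\begin{proof}
By \eqref{vanishing} and the exponential sequence, $H^2(\YY;\Z)=\Pic(\YY)$.
This group is $\Z\DD$, because $\Cl(Y)=\Z D$ and $\DD$ is Cartier.
The stack $\YY$ is proper and $\YY\setminus\DD=X$, so
$$H^i(\YY,\DD;\Z)=H^i_c(X;\Z)=0\qquad (i=2,3).$$
Therefore $H^2(\DD;\Z)=\Z\,c_1(\NN)$.
Since $H^1(\DD,\OO_\DD)=H^1(D,\OO_D)=0$ by Kawamata--Viehweg vanishing, $\Pic(\DD)$ injects into this group.
This proves the first claim, and it shows that $D$ has Picard number $1$.

Thus $D$ is a rational surface with klt singularities and $-K_D$ is ample.
By Theorem \ref{belousov} and (A1), $G$ fixes each singular point.
Let $\wt D$ be the minimal resolution.
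The dual graph of a klt surface singularity is a chain or a star with three branches, so $G$ preserves every exceptional curve.
Hence $G$ acts trivially on $\Pic(\wt D)\otimes\Q$.
A $(-1)$-curve would then be invariant, and its contraction would contradict (A1).
So $\wt D$ is $\PP^2$ or a Hirzebruch surface $\F_n$ with $n\neq 1$.
The second claim follows, since $D$ has Picard number $1$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lowdegree}
There is an invariant polynomial on $X$ which has a pole of order $d$ along $D$, for some $0<d<a$.

\begin{proof}
We choose an invariant curve $\Sigma\cong\PP^1$ in the smooth locus of $D$.
If $D=\PP^2$, then $G$ has no fixed point by (A1), so it acts through an irreducible $3$-dimensional representation.
This representation is orthogonal; we let $\Sigma$ be the invariant conic and put $n=4$.
If $D=\PP(1,1,n)$, the members of $|\OO(n)|$ which miss the vertex form an affine space, and we let $\Sigma$ be one which is fixed by $G$.
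In both cases $G$ acts faithfully on $\Sigma$, and
$$\Sigma^2=n,\qquad -K_D\equiv\Big(1+\frac2n\Big)\Sigma,\qquad \Delta\equiv\delta\Sigma\ \text{ with }\ 0\leq\delta<1+\frac2n .$$

\smallskip
\textit{Step 1: $p^*\Delta$ is Cartier.}
Over the smooth locus of $D$ we have $p^*\Delta=K_\DD-p^*K_D$, which is Cartier by \eqref{adjunction}.
So it is enough to see that $\Delta$ misses the vertex when $D$ is a cone.
Let $E\subset\F_n$ be the exceptional curve, on which $G$ acts faithfully by (A1).
The pull-back of $K_D+\Delta$ is $K_{\F_n}+\wt\Delta+bE$, where $\wt\Delta$ is the strict transform and $b<1$.
Intersecting with $E$ gives $\wt\Delta\cdot E=2-(1-b)n<2$.
By (A2), $\wt\Delta$ is disjoint from $E$.

\smallskip
\textit{Step 2: $\Sigma$ can be chosen so that $\Delta=\delta\Sigma$.}
If $D=\PP^2$, then $\Delta\cdot\Sigma<6$.
By (A2), $\Delta$ has no component other than $\Sigma$.

Let $D=\PP(1,1,n)$.
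Each $C_j$ misses the vertex, so $C_j\sim d_j\Sigma$ for an integer $d_j\geq1$, and $\delta=\sum d_j(1-1/e_j)$.
If $\delta<1$, then either $\Delta=0$, or $\Delta$ has a single component and this has $d_j=1$.
In the latter case we take that component as $\Sigma$.
It remains to exclude $\delta\geq 1$.

If $\delta=1$, the Cartier divisor $p^*(\Delta-\Sigma)$ is numerically trivial, so it is principal by Lemma \ref{boundary}.
As $\DD$ and $D$ have the same function field, $\Delta-\Sigma$ is the divisor of a function on $D$.
This is impossible, since its coefficients are not all integers.

If $\delta>1$, then $\delta\geq\frac12+\frac23$, and so $n<12$.
Choose a component of $\Delta$ other than $\Sigma$, with ramification index $e$, and let $C'\sim d'\Sigma$ be its $G$-orbit.
By (A2) we have $d'n=C'\cdot\Sigma\geq12$.
Thus $d'\geq 2$ and
$$\frac{d'}{2}\leq d'\Big(1-\frac1e\Big)\leq\delta<1+\frac2n\leq 1+\frac{d'}6 .$$
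This forces $d'=2$ and $\delta<4/3$.
Then $e=2$ and $\Delta$ has no further component, so $\delta=1$, a contradiction.

\smallskip
\textit{Step 3: lifting.}
Now $\Delta=\delta\Sigma$ with $\delta<1$, and $p^*(\Sigma-\Delta)$ is a nonzero effective invariant Cartier divisor.
By Lemma \ref{boundary} it is cut out by a section of $\NN^{\otimes d}$ for some $d>0$, and this section is invariant.
We have
$$d\NN\equiv(1-\delta)\,p^*\Sigma,\qquad a\NN\equiv\Big(1+\frac2n-\delta\Big)p^*\Sigma,$$
so $d<a$.
By \eqref{vanishing}, the restriction $H^0(Y,\OO_Y(dD))\to H^0(\DD,\NN^{\otimes d})$ is surjective.
Averaging a lift of our section over $G$ gives the required polynomial.
\end{proof}
\end{lemma}

\begin{proposition}\label{dim0closed}
If $Z$ is a point and $U=X$, there is a negative invariant polynomial.

\begin{proof}
Let $f$ be given by Lemma \ref{lowdegree} and let $S$ be a component of a general fiber $f=c$.
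The form $\eta=\Res\big(\omega/(f-c)\big)$ is regular and nowhere zero on $S$.
So every logarithmic $m$-canonical form on $S$ is $\varphi\eta^m$ for some $\varphi\in\OO(S)$.
Let $S^\nu$ be the normalization of the closure of $S$ in $Y$.
We show that $\varphi$ vanishes along each component of the nonempty curve $S^\nu\setminus S$.

Work in a chart of $\YY$, over a general point of the image of this component.
The chart is smooth there, because $\DD$ is a normal Cartier divisor.
Let $u$ be a local equation of $\DD$.
Then $\omega=u^{-a-1}\omega_0$ for a local generator $\omega_0$ of the canonical sheaf.
The function $\psi=u^d(f-c)$ is a reduced local equation of the closure of the fiber, and
$$\eta=u^{d-a-1}\,\Res(\omega_0/\psi).$$
The last factor generates the dualizing sheaf of $\{\psi=0\}$, so it has no zeros on the normalization.
Since $a+1-d\geq2$, the form $\eta$ has a pole of order at least $2$ along every curve of the normalization lying over $\DD$.
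On the other hand $\varphi\eta^m$ has poles of order at most $m$.
Hence $\varphi$ vanishes along these curves.

Thus $\varphi$ is regular on the projective surface $S^\nu$ and has a zero, so $\varphi=0$.
\end{proof}
\end{proposition}

\begin{theorem}\label{A5}
Every algebraic action of $A_5$ on $\A^3$ has a fixed point.

\begin{proof}
We may assume that the action is faithful.
By Lemma \ref{mmp} there is a Mori model.
If its base is a point, Propositions \ref{dim0open} and \ref{dim0closed} give a negative invariant polynomial, and then Lemma \ref{mmp} gives another Mori model with $\dim Z\geq1$.
So there is always a Mori model with $\dim Z\geq 1$.
By Proposition \ref{dim2} its base is a curve, and Proposition \ref{dim1} applies.
\end{proof}
\end{theorem}

\section{The fixed point theorem and some applications}

We can now combine the two previous sections.

\begin{theorem}\label{main}
Every algebraic action of a finite group on $\A^3$ has a fixed point.

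\begin{proof}
We may assume that the group $G$ acts faithfully.
If $G_0\neq1$, Theorems \ref{reductionthm} and \ref{A5} show that $X^{G_0}$ is a point or a line.
The group $G$ acts on it and so has a fixed point.
If $G_0=1$, then $G$ embeds in $\C^*$ and is cyclic.
Since $X$ has the $G$-homotopy type of a finite acyclic $G$-complex, a generator of $G$ has a fixed point by the Lefschetz theorem.
\end{proof}
\end{theorem}

By \cite{KR}, every faithful action of a non-finite reductive group on $\A^3$ is linearizable.
This gives:

\begin{corollary}\label{reductive}
Every algebraic action of a reductive group on $\A^3$ has a fixed point.
\end{corollary}

The description of $X^{G_0}$ also gives information over fields which are not algebraically closed.

\begin{corollary}\label{fields}
Let $k$ be a field of characteristic $0$.
Every finite subgroup $G$ of $\Aut(\A^3_k)$ is isomorphic to a subgroup of $\GL_3(k)$.
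If $G$ is not cyclic, it fixes a $k$-rational point.

\begin{proof}
The action is defined over a finitely generated subfield, so we may assume that $k\subseteq\C$.
If $G_0=1$, the Jacobian embeds $G$ in $k^*$, so $G$ is cyclic and embeds in $\GL_3(k)$.
Otherwise, by Theorems \ref{reductionthm} and \ref{A5}, the fixed scheme of $G_0$ is a $k$-form of a point or of $\A^1$.
In characteristic $0$ these forms are trivial.
So $G$ fixes a rational point: in the second case we take the barycenter of the orbit of any rational point of the line.
The action on the tangent space at this point embeds $G$ in $\GL_3(k)$.
\end{proof}
\end{corollary}

For example, by Minkowski's bound the order of a finite subgroup of $\Aut(\A^3_\Q)$ divides $48$.
Since the Jordan constant of $\GL_3(\C)$ is $360$ \cite{Col}, we also obtain:

\begin{corollary}
Every finite subgroup of $\Aut(\A^3_\C)$ has a normal abelian subgroup of index at most $360$, and this bound is attained.
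\end{corollary}

\end{document}
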